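# Asymptotic equivalence of quantum state tomography and Gaussian matrix models in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare $n$ copies of an unknown $d\times d$ density matrix of rank $r$, before any measurement is chosen, with a quantum Gaussian matrix model. The nonzero eigenvalues are assumed comparable, but they need not be distinct. On a neighborhood of radius $\epsilon\ge r/\sqrt n$, the Le Cam distance between the two experiments is at most $Cr\epsilon$, whatever the dimension. For $r\ge2$ we prove a matching lower bound. At the radius to which the state can be estimated, quantum local asymptotic normality therefore holds if and only if $n/(r^3d)\to\infty$. Near the maximally mixed state, the quantum experiment is asymptotically equivalent to ordinary Gaussian trace regression if $n/d^4\to\infty$, and otherwise to no classical experiment.

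## 1. Introduction

Estimation of a large matrix from observations with Gaussian errors is well understood, in particular when the matrix has low rank [Koltchinskii, Lounici and Tsybakov (2011)]. Quantum state tomography also asks for a large matrix, the density matrix $\rho$ of a quantum system, and methods for the first problem have been adapted to the second [Gross et al. (2010)]. Wang (2013) asked whether the two problems are equivalent in the sense of Le Cam. He proved that the outcomes of measuring prescribed observables, each sufficiently many times, are asymptotically equivalent to Gaussian trace regression.

That comparison starts after the measurements have been fixed. An experimenter, however, holds the state $\rho^{\otimes n}$, and optimal procedures measure all copies jointly. For rank $r$ and dimension $d$, consistent estimation is then possible exactly when $n/(rd)\to\infty$ [O'Donnell and Wright (2016), Haah et al. (2017), Scharnhorst, Spilecki and Wright (2025)]. A Gaussian approximation that covers every procedure must approximate $\rho^{\otimes n}$ itself.

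Such approximations are known as quantum local asymptotic normality. They were proved by Guţă and Kahn (2006) for qubits, by Kahn and Guţă (2009) for fixed $d$ and distinct positive eigenvalues, and by Lahiry and Nussbaum (2024) for low rank states in fixed dimension. Butucea, Guţă and Nussbaum (2018) allow infinite dimension, but only pure states. Recent applications to cloning [Fei and Wang (2026)] and state conversion [Yamaguchi and Tajima (2026)] keep the dimension fixed. Ning (2026) gives finite sample bounds for the outcome of a particular collective measurement. To our knowledge, no earlier equivalence theorem for $\rho^{\otimes n}$ treats mixed states whose rank or dimension grows with $n$.

This paper determines the order of the Le Cam distance in that setting. For $r\ge2$, comparable nonzero eigenvalues, and neighborhoods of the size of the estimation error, the order is
$$\min\Big\{1,\sqrt{r^3(d+\log n)/n}\Big\}.$$
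For bounded rank, equivalence thus holds as soon as consistent estimation is possible. For growing rank it requires an additional factor $r^2$ in the sample size.

The proof starts from the random purification channel of Tang, Wright and Zhandry (2025), used for estimation by Pelecanos et al. (2025) and Zhou (2026). It represents a Poisson number of copies as a coherent state averaged over an orbit of the unitary group. The Gaussian model is a coherent state averaged over the tangent plane to that orbit. We construct a unitary that straightens the orbit. The remaining errors are too large to discard one by one, but they have mean zero, and we show that only their squares matter.

Section 2 describes the models. Sections 3 and 4 state the upper and lower bounds, and Section 5 derives the thresholds. Proofs are in Section 6, and the technical lemmas are proved in the Appendix.

## 2. Statistical models

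### 2.1. Quantum experiments

An experiment is a family $\mathcal E=\{\omega_\rho:\rho\in\Theta\}$ of normal states on a von Neumann algebra. It is classical if the $\omega_\rho$ are probability distributions. Write $\|\cdot\|_{\rm tr}$ for half the trace norm, which is total variation in the classical case. Define
$$\delta(\mathcal E,\mathcal E')=\inf_\Lambda\sup_{\rho\in\Theta}\|\Lambda(\omega_\rho)-\omega'_\rho\|_{\rm tr},\qquad \Delta(\mathcal E,\mathcal E')=\max\{\delta(\mathcal E,\mathcal E'),\delta(\mathcal E',\mathcal E)\},$$
where $\Lambda$ ranges over quantum channels. Channels into a classical experiment are measurements, and channels out of one are measurable state preparations. If $\Delta<a$, every procedure in either experiment has a counterpart in the other whose risk differs by at most $a$, for every loss with values in $[0,1]$.

### 2.2. Quantum state tomography

Fix a density matrix $\rho_0=r^{-1}\operatorname{diag}(D^2,0)$, where $D=\operatorname{diag}(D_1,\dots,D_r)$ and $D_1\ge\dots\ge D_r>0$. Let $\Theta(\epsilon)$ consist of the density matrices
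$$\rho=\frac1r\begin{pmatrix}A\\B\end{pmatrix}\begin{pmatrix}A\\B\end{pmatrix}^{\dagger},\qquad A=A^\dagger,\quad\|A-D\|\le\epsilon,\quad\|B\|\le\epsilon. \tag{1}$$
Here $A$ is $r\times r$, $B$ is $(d-r)\times r$, and $\|\cdot\|$ is the operator norm. For $\epsilon<D_r$ this is a neighborhood of $\rho_0$ among the states of rank $r$, and $\rho$ determines $(A,B)$. The tomography experiment is
$$\mathcal Q_n=\{\rho^{\otimes n}:\rho\in\Theta(\epsilon)\}.$$

### 2.3. The Gaussian matrix model

Put $N=n/r$ and $\mathcal LX=DX+XD$. For a matrix $Z$, let $|Z\rangle$ be the coherent state with one mode for each entry and amplitudes $\sqrt N Z_{jl}$. We identify unit vectors with the states they define.

Let $\hat Z$ be an $r\times r$ matrix of annihilation operators divided by $\sqrt N$, and put
$$\hat X=\mathcal L^{-1}(\hat ZD+D\hat Z^\dagger).$$
Let $\mathcal R_0$ restrict states to the algebra generated by the unitaries $\exp\{\mathrm i\operatorname{tr}(T\hat X)\}$, $T$ Hermitian. The Gaussian matrix model is
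$$\mathcal G_n=\{\mathcal R_0|H\rangle\otimes|B\rangle:\rho\in\Theta(\epsilon)\},\qquad H=A+\mathcal L^{-1}(B^\dagger B). \tag{2}$$
This is a shift model with known covariance. It has the following independent components.

1. Normal variables $N(H_{jj},1/(4N))$, and complex normal variables $CN(H_{lj},1/(4N))$ for $j<l$ with $D_j=D_l$.
2. For $D_j>D_l$, a thermal oscillator with mean photon number $D_l^2/(D_j^2-D_l^2)$, displaced by $\{N(D_j+D_l)/(D_j-D_l)\}^{1/2}H_{lj}$.
3. One coherent state for each entry of $B$.

To first order in $\rho-\rho_0$ this is the usual limit model, with one additional ancillary normal coordinate. The square root coordinates in (1) play the role of the drift $\sqrt f$ in Nussbaum (1996).

## 3. Asymptotic equivalence

We impose two conditions.

**(C1)** $\kappa^{-1}\le D_j\le\kappa$ for all $j$, where $\kappa$ is fixed.

**(C2)** $r/\sqrt n\le\epsilon\le c_0$, where $c_0>0$ is a sufficiently small constant depending only on $\kappa$.

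Throughout, $c$ and $C$ denote positive constants that depend only on $\kappa$ and may change between occurrences.

**Theorem 1.** *Under (C1) and (C2), for all $1\le r\le d$,*
$$\Delta(\mathcal Q_n,\mathcal G_n)\le Cr\epsilon.$$

**Remark 1.** The bound involves neither $d$ nor the gaps between eigenvalues. It is therefore uniform across the transition from a thermal oscillator to a classical variable. For a fixed $\rho_0$, condition (C1) is automatic, and neighborhoods of radius $t/\sqrt n$ with $t\ge r$ give a distance $O(t/\sqrt n)$.

## 4. Lower bounds

**Theorem 2.** *Assume (C1), (C2) and $r\ge2$, and put $\epsilon_0=\sqrt{r(r+\log n)/n}$. There is a constant $L=L(\kappa)$ such that the following hold whenever $\epsilon\ge L\epsilon_0$.*

(a) $\Delta(\mathcal Q_n,\mathcal G_n)\ge c\min(1,r\epsilon)$.

(b) $\Delta(\mathcal Q_n,\mathcal C)\ge c\min(1,r\epsilon)$ *for every classical experiment $\mathcal C$ indexed by $\Theta(\epsilon)$.*

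The proof of Theorem 2 moves the eigenvalues of $\rho$. When $d\gg r$, one might hope for a better approximation after learning them more accurately. The next theorem shows that the obstruction remains when they are known exactly.

**Theorem 3.** *Assume (C1), (C2) and $r\ge2$, and put $\epsilon_1=\sqrt{rd/n}$. Restrict both experiments to the states in $\Theta(\epsilon)$ that have the same eigenvalues as $\rho_0$. There is a constant $L=L(\kappa)$ such that, if $d\ge L(r+\log n)$ and $\epsilon\ge L\epsilon_1$, then*
$$\Delta(\mathcal Q_n,\mathcal G_n)\ge c\min(1,r\epsilon_1)-C\epsilon_1\sqrt{\log(1/\epsilon_1)}.$$

**Remark 2.** Theorems 2(a) and 3 concern the model (2). We do not claim a lower bound for every parametrization of every quantum Gaussian model. Theorem 2(b) has no such restriction among classical experiments.

## 5. Low rank density matrices and trace regression

Now let $r$, $d$ and $\rho_0$ depend on $n$. With $L$ as in Theorem 2, take
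$$\epsilon=\epsilon_n=L\sqrt{r(d+\log n)/n},$$
and assume $\epsilon_n\le c_0$.

**Corollary 1.** *Under (C1), for $2\le r\le d$,*
$$\Delta(\mathcal Q_n,\mathcal G_n)\asymp\min\Big\{1,\sqrt{r^3(d+\log n)/n}\Big\}.$$
*The experiments are asymptotically equivalent if and only if $r^3d/n\to0$.*

**Remark 3.** The radius $\epsilon_n$ is the scale at which the data locate the state. Heterodyning the state (4) below gives the matrix factor in (1), up to a right unitary, with operator norm error $O(\epsilon_n)$ with probability at least $1-1/n$.

Next take $\rho_0=I/d$, with $d\ge2$. Let $\sigma_1,\dots,\sigma_{d^2-1}$ be traceless Hermitian matrices with $\operatorname{tr}(\sigma_j\sigma_l)=d\,1(j=l)$, for example the nonidentity Pauli matrices. Let $\mathcal Y_n$ be the trace regression experiment
$$Y_j=\operatorname{tr}(\sigma_j\rho)+n^{-1/2}\xi_j,\qquad j=1,\dots,d^2-1, \tag{3}$$
with independent standard normal errors.

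**Corollary 2.** *If $d^4/n\to0$, then $\Delta(\mathcal Q_n,\mathcal Y_n)\to0$. Otherwise, no sequence of classical experiments is asymptotically equivalent to $\mathcal Q_n$.*

**Remark 4.** In the design of Wang (2013), variance $1/n$ in every coordinate of (3) costs $n$ copies for each observable. Here $n$ copies are used in total. Moreover, they can be approximately prepared again from the regression data.

## 6. Proofs

### 6.1. Basic facts and technical lemmas

Put
$$\tau=\sqrt{r/N}=r/\sqrt n,\qquad\alpha=\tau/\sqrt\epsilon,\qquad\beta=r\epsilon.$$
In Lemmas 1–4 we assume that $\tau\le\epsilon$ and that $\beta$ is sufficiently small. Then $\alpha^2\le\tau$ and $\epsilon\alpha\le\tau$.

Regard $\mathbb M=\mathbb C^{r\times r}$ as a real space with inner product $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}X^\dagger Y$ and norm $|X|$. We normalize the Schatten norms of $X\in\mathbb M$ and of real linear maps $T$ on $\mathbb M$ by
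$$\|X\|_p=r^{-1/p}\|X\|_{S_p},\qquad[T]_p=r^{-2/p}\|T\|_{S_p}.$$
The transpose of $T$ is $T^\top$. Every $Z=Q+\mathrm iP$, with $Q,P$ Hermitian, decomposes uniquely as $Z=x(Z)+\mathrm iDk(Z)$ with $x(Z),k(Z)$ Hermitian. Explicitly,
$$k(Z)=2\mathcal L^{-1}P,\qquad x(Z)=\mathcal L^{-1}(ZD+DZ^\dagger)=Q-\mathcal JP,\qquad(\mathcal JP)_{jl}=\mathrm i\frac{D_j-D_l}{D_j+D_l}P_{jl}.$$
We have $\mathcal J^\top=-\mathcal J$ and $\|\mathcal J\|\le1-c$. Since $\mathcal L^{-1}X=\int_0^\infty e^{-tD}Xe^{-tD}dt$, all these maps have norm at most $C$ on every $S_p$, $1\le p\le\infty$. Displacements by matrices $\mathrm iDK$, $K$ Hermitian, do not affect $\mathcal R_0$.

Let $\gamma(Z,\Sigma)$ be the Gaussian state whose Wigner function has mean $Z$ and covariance $\Sigma/(4N)$, so that $|Z\rangle=\gamma(Z,I)$. See Weedbrook et al. (2012) for standard Gaussian operations. We use four facts.

**(F1)** The random purification channel maps $m$ copies of any state of rank at most $r$ to the average of $m$ copies of a Haar random purification in $\mathbb C^d\otimes\mathbb C^r$ [Tang, Wright and Zhandry (2025)]. Let $\mathcal P_n$ be the Poisson experiment with states $\bigoplus_me^{-\operatorname{tr}(n\rho)}(n\rho)^{\otimes m}/m!$. Applying the channel for each $m$ gives
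$$E_U\,|AU\rangle\otimes|BU\rangle,\qquad U\text{ Haar distributed on }U(r). \tag{4}$$
Indeed, the scalar phase of $U$ removes the coherences between particle numbers. Conversely, let $\mathcal R$ count particles and discard their $\mathbb C^r$ registers. It maps $|A\rangle\otimes|B\rangle$ to the Poisson state. It is invariant under the unitaries $|Z\rangle\otimes|Z'\rangle\mapsto|ZU\rangle\otimes|Z'U\rangle$, which we call right rotations.

**(F2)** Consider two normal laws, or two pure Gaussian states, with means $Z,Z'$ and covariances $\Sigma/(4N),\Sigma'/(4N)$, where $cI\le\Sigma,\Sigma'\le CI$. Their distance is at most
$$C\sqrt n\,\|Z-Z'\|_2+Cr[\Sigma-\Sigma']_2.$$
This follows from the formulas for the Hellinger affinity and for the overlap of Wigner functions. In particular, errors $O(\epsilon\tau)$ in the mean and $O(\epsilon)$ in the covariance cost $O(\beta)$.

**(F3)** For invertible $X,Y$ and any unitarily invariant norm, the unitary polar factors satisfy $\|\operatorname{pol}X-\operatorname{pol}Y\|\le2\|X-Y\|/(s_{\min}(X)+s_{\min}(Y))$ [Li (1995)].

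**(F4)** A centered Gaussian $G\in\mathbb M$ with covariance at most $I/r$ satisfies $E\|G\|^8\le C$.

Call $(K,w)$ *admissible* if both are functions of one standard normal vector $g$ and the following conditions hold.

- $K$ is Hermitian, has a symmetric law, and is $C(N\epsilon)^{-1/2}$-Lipschitz in $g$ for the norm $|\cdot|$.
- $\|K\|\le C\alpha\beta^{-1/8}$ and $E\|K\|^4\le C\alpha^4$.
- $w\in\mathbb M$ is a linear function of $g$ with norm at most $C(\epsilon/N)^{1/2}$.

Then $E\|w\|^4\le C\epsilon^2\tau^4$, so the event $\mathcal A=\{\|w\|\le\tau\}$ has probability at least $1-C\beta$. On this event,
$$\sqrt r\,(\epsilon+\|K\|+\|w\|)\le C\beta^{3/8}. \tag{5}$$
All channels below are independent of the unknown $(A,B)$.

**Lemma 1.** (a) *A channel maps the state of $\mathcal P_n$ to within $C\beta$ of $E\,|Ae^{\mathrm iK}+w\rangle\otimes|Be^{\mathrm iK}\rangle$, for an admissible pair $(K,w)$.*

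(b) *A channel maps the state of $\mathcal G_n$ to within $C\beta$ of $E\,|H+\mathrm iDK+w\rangle\otimes|B\rangle$, for an admissible pair with $w$ Hermitian.*

**Lemma 2.** *Put $M=\mathcal L^{-1}(B^\dagger B)$. There is a unitary $W$ such that, for all $Z\in\mathbb M$ and Hermitian $K$,*
$$\big\|W(|Z\rangle\otimes|Be^{\mathrm iK}\rangle)-|Z+M\rangle\otimes|B\rangle\big\|_{\rm tr}\le C\sqrt n\,\epsilon\,\big(\|k(Z)-K\|+\epsilon\|K\|+\tau\big).$$

We need Taylor estimates that do not depend on $r$. Call a real bilinear map $\mathfrak b$ a *product* if it is a sum or integral of maps $(X,Y)\mapsto T_3(T_1X\cdot T_2Y)$ with $T_1,T_2,T_3$ real linear. We require that the product of their three operator norms, on any three Schatten classes with exponents in $(1,\infty)$, have sum or integral bounded in terms of $\kappa$ and the exponents. By taking adjoints and by duality, products are closed under exchanging the arguments and under transposition in either argument. Hölder's inequality gives
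$$\|\mathfrak b(X,Y)\|_p\le C\|X\|_{p_1}\|Y\|_{p_2},\qquad[\mathfrak b(X,\cdot)]_p\le C\|X\|_p,\qquad\|\mathfrak b(X,Y)\|_p\le C|X|\,\|Y\|_p, \tag{6}$$
where $1/p=1/p_1+1/p_2$. The second bound uses that $T_2,T_3$ are bounded on $S_2$. The third follows from the first, in unnormalized norms, with $p_1=p_2=2p$.

Call a smooth map $F$ of one or several matrices *tame* if, throughout a Frobenius ball of radius $c$ about zero,
$$\|d^mF(Y_1,\dots,Y_m)\|_p\le C\prod_j\|Y_j\|_{p_j}\quad(1\le m\le4),$$
$$[d^{m+1}F(Y_1,\dots,Y_m,\cdot)]_p\le C\prod_j\|Y_j\|_{p_j}\quad(1\le m\le3),$$
whenever $p,p_j\in[2,8]$ and $1/p=\sum1/p_j$.

By (6), products and the matrix exponential are tame. So is $(P,Y)\mapsto(I+\mathfrak b(P,\cdot))^{-1}Y$. Its derivatives are chains of resolvents and products, and the third bound in (6) controls both the resolvents and the products with a base point as argument. The chain rule and Hölder's inequality show that substituting tame maps vanishing at zero into a tame map preserves tameness.

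**Lemma 3.** *There are tame maps $\Phi_\pm$, a symmetric product $\mathfrak q$, and unitaries $V_\pm$ with the following properties.*

(a) *$\Phi_\pm(h)=h$ for Hermitian $h$, $\Phi_\pm(b)=b\pm\mathfrak q(b,b)+O(|b|^3)$, and*
$$x\big(\mathfrak q(\mathrm iDK,\mathrm iDK)\big)=\tfrac12x(DK^2)\quad\text{for Hermitian }K. \tag{7}$$

(b) *For $|b|\le c$, the state $V_\pm|D+b\rangle$ is within $Cr\tau$ of the pure state $\gamma\big(D+\Phi_\pm(b),\Phi_\pm'(b)\Phi_\pm'(b)^\top\big)$.*

Define the tame maps
$$\Psi_+(h,K,w)=\Phi_+\big((D+h)e^{\mathrm iK}+w-D\big),$$
$$\Psi_-(h,K,w)=\big(D+\Phi_-(h+\mathrm iDK+w)\big)e^{-\mathrm iK}-D,$$
and put $\Sigma_\pm=(\partial_w\Psi_\pm)(\partial_w\Psi_\pm)^\top$, with the derivative taken over all $w\in\mathbb M$. Let $\mathcal T$ be the channel that displaces by $2\mathrm iD\mathcal L^{-1}P_0$, where $P_0$ is a centered Hermitian Gaussian matrix with covariance $C_0I/(4N)$.

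**Lemma 4.** *For a suitable $C_0=C_0(\kappa)$, every admissible pair, and every Hermitian $h$ with $\|h\|\le C\epsilon$,*
$$\big\|E\big[1_{\mathcal A}\,\mathcal T\gamma(D+x(\Psi_\pm),\Sigma_\pm)\big]-\mathcal T|D+h\rangle\big\|_{\rm tr}\le C\beta.$$

**Lemma 5.** *Let $s=\lceil\sqrt n\rceil$. For any family of density matrices, if $\delta(\mathcal P_m,\mathcal P_{m+2s})\le a$ for all integers $m\in[n/2,2n]$, then $\Delta(\mathcal Q_n,\mathcal P_n)\le C(a+1/n)$.*

Call a random vector in $\mathbb C^m$ a *Husimi vector* if it is distributed as the heterodyne outcome of some $m$-mode state, normalized so that the vacuum gives independent $CN(0,1)$ coordinates. Let $\Gamma_m$ be gamma distributed with shape $m$ and unit scale, and put $p_m=P(\Gamma_m\le m)$. By Stirling's formula its density is at most $C/\sqrt m$, and
$$P\{\Gamma_m\le m(1+t)\}\ge p_m+c\min(1,t\sqrt m),\qquad t\ge0. \tag{8}$$

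**Lemma 6.** (a) *A Husimi vector $\omega$ satisfies $P(|\omega|^2\le m)\le p_m$. The class of Husimi vectors is closed under translations, unitary maps and deletion of coordinates. If $\omega,\omega'$ are independent Husimi vectors and $0\le t_j\le1$, then $(\sqrt{t_j}\,\omega_j\pm\sqrt{1-t_j}\,\omega_j')_j$ is a Husimi vector.*

(b) *Let $z_j,\xi_j$ be independent $CN(0,1)$ variables, and let mode $j$ be coherent with amplitude $(z_j+\sqrt{u_j}\,\xi_j)/\sqrt{\eta_j}$, where $u_j\ge0$ and $\eta_j>0$. Put $v_j=u_j+\eta_j$ and $s_j=v_j/(1+v_j)$. Conditionally on the outcome of any measurement of the modes, $(z_j/\sqrt{s_j})_j$ is a Husimi vector.*

### 6.2. Proofs of Theorems 1–3

**Proof of Theorem 1.** We may assume that $\beta$ is small. We first prove
$$\Delta(\mathcal P_n,\mathcal G_n)\le C\beta. \tag{9}$$
This part does not use the trace normalization of $\rho$ or $\rho_0$.

*From $\mathcal P_n$ to $\mathcal G_n$.* Apply Lemma 1(a) and then $W$. We have
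$$\|k(Ae^{\mathrm iK}+w)-K\|\le C(\epsilon\|K\|+\|K\|^2+\|w\|), \tag{10}$$
and the right side has second moment at most $C\tau^2$. By Lemma 2, the output is within $C\beta$ of $E|Ae^{\mathrm iK}+M+w\rangle\otimes|B\rangle$. Since $E\|M(e^{\mathrm iK}-I)\|\le C\epsilon\tau$, (F2) lets us replace it by $E|He^{\mathrm iK}+w\rangle\otimes|B\rangle$.

Now apply $V_+$ and $\mathcal R_0$ to the first factor, and put $h=H-D$. By (5) and Lemma 3, this factor is within $C\beta$ of
$$E\big[1_{\mathcal A}\mathcal R_0\gamma(D+\Psi_+,\Sigma_+)\big]=\mathcal R_0E\big[1_{\mathcal A}\mathcal T\gamma(D+x(\Psi_+),\Sigma_+)\big].$$
By Lemma 4 it is within $C\beta$ of $\mathcal R_0\mathcal T|H\rangle=\mathcal R_0|H\rangle$.

*From $\mathcal G_n$ to $\mathcal P_n$.* Apply Lemma 1(b) and then $W^\dagger$. By Lemma 2 with $Z=A+\mathrm iDK+w$, the output is within $C\beta$ of $E|A+\mathrm iDK+w\rangle\otimes|Be^{\mathrm iK}\rangle$. Apply $V_-$ and then $\mathcal R$, and put $h=A-D$. Lemma 3 and the invariance of $\mathcal R$ under right rotation by $e^{-\mathrm iK}$ give, within $C\beta$,
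$$E\big[1_{\mathcal A}\mathcal R\{\gamma(D+\Psi_-,\Sigma_-)\otimes|B\rangle\}\big]. \tag{11}$$

For a pure state $\gamma(D+b,\Sigma)$ with $cI\le\Sigma\le CI$, compare displacement by $\mathrm iDK'$ with right rotation by $e^{\mathrm iK'}$. By (F2) and $\tau\le\epsilon$,
$$\begin{aligned}&\big\|\mathcal R\{\gamma(D+b+\mathrm iDK',\Sigma)\otimes|B\rangle\}-\mathcal R\{\gamma(D+b,\Sigma)\otimes|B\rangle\}\big\|_{\rm tr}\\&\qquad\le C\sqrt n\,\|K'\|_4\big(\|b\|_4+\|K'\|_4+\epsilon\big).\end{aligned} \tag{12}$$
Since $\Psi_-(h,0,0)=h$ and $\partial_K\Psi_-(0)=0$, the norm $\|\Psi_--h\|_4$, and hence $\|k(\Psi_-)\|_4$, is bounded on $\mathcal A$ by the right side of (10). The displacement in $\mathcal T$ also has second moment $O(\tau^2)$ in this norm.

By (12), at cost $C\beta$ we may therefore replace $\Psi_-$ by $x(\Psi_-)$ in (11) and insert $\mathcal T$. Lemma 4 then gives $\mathcal R\{\mathcal T|A\rangle\otimes|B\rangle\}$. A further use of (12) removes $\mathcal T$ and leaves the Poisson state. This proves (9).

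*Fixed sample size.* After centering and rescaling, $\mathcal G_m$ is a fixed restriction of a coherent state with amplitudes $\sqrt{m/r}\,(H-D,B)$. Hence
$$\Delta(\mathcal G_m,\mathcal G_{m'})\le C\epsilon\,|\sqrt m-\sqrt{m'}|.$$
Together with (9), applied with radius $2\epsilon$, this verifies the hypothesis of Lemma 5 with $a=C\beta$. The theorem follows from the triangle inequality. ∎

**Proof of Theorem 2.** Put $\ell=\min(\lfloor r/2\rfloor,\lfloor1/\epsilon\rfloor)$ and $m=\ell^2$. Define a $2\ell\times2\ell$ diagonal matrix $D'$ by
$$D_j'^2=D_j^2+\frac{\epsilon}{4\kappa}\quad(j\le\ell),\qquad D_l'^2=D_l^2-\frac{\epsilon}{4\kappa}\quad(\ell<l\le2\ell).$$
Let $z$ be an $\ell\times\ell$ matrix of independent $CN(0,1)$ variables. Take $B=0$, and let $A$ agree with $D$ except for the leading block
$$\lambda_zD'+N^{-1/2}\begin{pmatrix}0&z^\dagger\\z&0\end{pmatrix},$$
where the scalar $\lambda_z$ enforces $\operatorname{tr}\rho=1$. Outside an event of probability $1/n$, which we discard, $\|z\|\le C\sqrt{\ell+\log n}$. Then $|\lambda_z-1|\le C|z|^2/(N\ell)$, the block is within $C\epsilon_0$ of $D'$, and $\rho\in\Theta(\epsilon)$ for large $L$.

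These states are block diagonal. By Poisson thinning, their Poisson experiment is equivalent to that of the leading block. Apply (9) to this block, with center $D'$, radius $C\epsilon_0$ and the same $N$, and use Lemma 5 as before. On this submodel, $\mathcal Q_n$ is within $C\ell\epsilon_0$ of the Gaussian model centered at $D'$. Replacing $\lambda_z$ by one in that model costs on average $C\ell^{3/2}/\sqrt N\le C\ell\epsilon_0$.

Only the $m$ modes indexed by $e=(l,j)$, $j\le\ell<l\le2\ell$, then depend on $z$. They have the form in Lemma 6(b), with
$$v_e'=\frac{D_j'^2}{(D_j'+D_l')^2},\qquad\eta_e'=\frac{D_j'-D_l'}{D_j'+D_l'}\ge c\epsilon,\qquad s_e'=\frac{v_e'}{1+v_e'}.$$
Define $v_e,s_e$ in the same way from $D$. Then $s_e'\ge(1+c\epsilon)s_e$.

(a) Call an estimate $\hat z$ successful if $\sum_e|z_e-\hat z_e|^2/s_e'\le m$. By Lemma 6, every procedure in $\mathcal Q_n$ has average success probability at most $p_m+C\ell\epsilon_0$.

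In $\mathcal G_n$, heterodyning the oscillators and reading the classical variables gives $z_e$ with independent $CN(0,v_e)$ errors. The posterior mean has independent $CN(0,s_e)$ errors. By (8), it succeeds with probability at least $p_m+c\ell\epsilon-1/n$. For large $L$ this proves (a), since $\ell\epsilon\asymp\min(1,r\epsilon)$.

(b) We bound the performance of a measurement followed by a preparation, a problem studied for a single thermal mode by Guţă, Bowles and Adesso (2010). Passing from the $m$ modes to $\mathcal Q_n$, then to $\mathcal C$, and back gives such a channel. Its average error is at most $2\Delta(\mathcal Q_n,\mathcal C)+C\ell\epsilon_0$.

Heterodyne its output, obtaining $\omega$, and put $\hat z_e=\sqrt{\eta_e'}\,\omega_e/(1+v_e')$. Given the intermediate classical outcome, $\omega$ and $(z_e/\sqrt{s_e'})_e$ are independent Husimi vectors. With $s_e''=s_e'+\eta_e'/(1+v_e')^2$, Lemma 6(a) gives
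$$P\Big(\sum_e|z_e-\hat z_e|^2/s_e''\le m\Big)\le p_m.$$
Applied to the original modes, the same rule has independent $CN(0,s_e')$ errors. Since $s_e''\ge(1+c\epsilon)s_e'$, the probability is then at least $p_m+c\ell\epsilon$. This proves (b). ∎

**Proof of Theorem 3.** We use a decision problem in which the statistician chooses half of the column directions of $B$ and estimates $B$ in those directions.

Put $\ell=\min(r,\lfloor a/\epsilon_1\rfloor)$ and $b=\ell\epsilon_1$. We choose $a$ small and then $L$ large, so that $\ell\ge2$. Let
$$d'=d-r,\qquad m=d'\lfloor\ell/2\rfloor,\qquad t=\sqrt{2\log(1/\epsilon_1)},\qquad N'=(n-t\sqrt n)/r.$$
Let $z$ be a $d'\times\ell$ matrix of independent $CN(0,1)$ variables. Take $B=(z/\sqrt{N'},0)$ and $A=(D^2-B^\dagger B)^{1/2}$. Outside an event of probability $1/n$ we have $\|z\|\le C\sqrt{d'}$. Then $\rho\in\Theta(\epsilon)$, and $\rho$ has the eigenvalues of $\rho_0$ because $A^2+B^\dagger B=D^2$. The matrix $\Omega=z^\dagger z-d'I$ satisfies $E|\Omega|^2=d'\ell^2$ and $E\|\Omega\|^2\le Cd'\ell$.

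An action is a matrix $\hat z$ and a projection $\Pi$ of rank $\lfloor\ell/2\rfloor$ on $\mathbb C^\ell$. It succeeds if $2|(z-\hat z)\Pi|^2\le m$.

*The Gaussian model.* The map $T\mapsto(D^2-T)^{1/2}+\mathcal L^{-1}T$ has Frobenius Lipschitz constant $C\epsilon_1^2$ on $\|T\|\le C\epsilon_1^2$. So $H$ can be replaced by a constant at average cost $Cb\epsilon_1^2$. The coherent amplitude $z\sqrt{N/N'}$ can be replaced by $z$ at cost $Ct\epsilon_1$. By Lemma 6 with $u_j=0$ and $\eta_j=1$, every procedure in $\mathcal G_n$ succeeds with probability at most
$$p_m+C(b\epsilon_1^2+t\epsilon_1). \tag{13}$$

*A procedure for $\mathcal Q_n$.* From $n$ copies we obtain a Poisson sample of mean $rN'$, except with probability at most $\epsilon_1$. Keep the diagonal block of $\rho$ that depends on $z$, purify it by (F1), and heterodyne. Restricting $A$ and $D$ to their leading $\ell\times\ell$ blocks, we observe
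$$Y_1=(\sqrt{N'}A+\Xi)U,\qquad Y_2=(z+\Xi')U,$$
where $\Xi,\Xi'$ have independent $CN(0,1)$ entries. Use $\hat z=\frac12Y_2(\operatorname{pol}Y_1)^{-1}$ and a projection $\Pi$ that depends only on $Y_1Y_1^\dagger$. Neither involves $U$, so we set $U=I$.

Put $\bar A=(D^2-d'I/N')^{1/2}$, $\bar{\mathcal L}X=\bar AX+X\bar A$ and $\mu=-\bar{\mathcal L}^{-1}\Omega/\sqrt{N'}$. Then $E|\mu|^2\le Cb^2$. Replacing the mean of $Y_1$ by $\sqrt{N'}\bar A+\mu$ costs at most $CN^{-3/2}E(\|\Omega\||\Omega|)\le Cb\epsilon_1^2$.

Let $P_0$ be the joint law in which $Y_1=\sqrt{N'}\bar A+\Xi$. The likelihood ratio with respect to $P_0$ is $\exp(2\langle\Xi,\mu\rangle-|\mu|^2)$. It differs from $1+2\langle\Xi,\mu\rangle$ by at most $Cb^2$ in $L^1(P_0)$.

Under $P_0$, the matrices $e=(z-\Xi')/2$, $y=(z+\Xi')/2$ and $\Xi$ are independent. Let $I_0$ be the indicator of $2|e\Pi|^2\le m$, so that $E_0I_0=p_m$. We have $(z-\hat z)\Pi=e\Pi+u$, where $u=y\{I-(\operatorname{pol}Y_1)^{-1}\}\Pi$ is independent of $e$. By (F3), $E_0|u|^2\le Cb^2$.

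Condition on $u$, $\Pi$ and the complex coordinate of $e\Pi$ along $u$, and use the density bound for $\Gamma_{m-1}$. This shows that $I_0$ differs from the success indicator with $P_0$-probability at most $Cb/\sqrt m$. By Cauchy–Schwarz, the success probability is therefore at least
$$p_m+2E_0[I_0\langle\Xi,\mu\rangle]-C\big(b^{3/2}+b/\sqrt m+b\epsilon_1^2+\epsilon_1\big). \tag{14}$$
Since $z=e+y$, unitary invariance gives $E_0[I_0\Omega\mid\Xi]=-\nu\Pi$, where
$$\nu=\frac{E(m-\Gamma_m)_+}{2\lfloor\ell/2\rfloor}\ge c\sqrt{d'/\ell}.$$
Consequently
$$E_0[I_0\langle\Xi,\mu\rangle]=\frac{\nu}{\sqrt{N'}}E_0\operatorname{tr}(T\Pi),\qquad T=E_0\big[\tfrac12\bar{\mathcal L}^{-1}(\Xi+\Xi^\dagger)\mid Y_1Y_1^\dagger\big]. \tag{15}$$

Choose $\Pi$ to project onto eigenvectors for the $\lfloor\ell/2\rfloor$ largest eigenvalues of $T$. Let $T^0$ be the traceless part of $T$. Partial sums of decreasing eigenvalues are concave, so $\operatorname{tr}(T^0\Pi)\ge\|T^0\|_{S_1}/6$. Also $E_0\operatorname{tr}T=0$.

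For $j\ne l$, the variable $G_{jl}=(Y_1Y_1^\dagger)_{jl}/\sqrt{N'}$ satisfies $E_0[T_{jl}\overline{G_{jl}}]=1/2$ and $E_0|G_{jl}|^2\le C$. Thus $E_0|T^0|^2\ge c\ell^2$. Jensen's inequality gives $E_0\|T^0\|_{S_4}^4\le C\ell^3$, and Hölder's inequality then gives
$$E_0\|T^0\|_{S_1}\ge\frac{(E_0|T^0|^2)^{3/2}}{(E_0\|T^0\|_{S_4}^4)^{1/2}}\ge c\ell^{3/2}.$$
Hence (15) is at least $cb$. Comparing (14) with (13), for small $a$ and large $L$, gives $\Delta\ge cb-Ct\epsilon_1$. ∎

### 6.3. Proofs of corollaries

**Proof of Corollary 1.** The two bounds are Theorems 1 and 2(a). If $r^3d/n\to0$, then $r^4/n\to0$, and therefore $r^3\log n/n\to0$. ∎

**Proof of Corollary 2.** Here $D=I$, so $\hat X$ is a classical Hermitian Gaussian matrix with mean $A$ and covariance $dI/(4n)$. Since $2(A-I)=d\rho-I-(A-I)^2$, (F2) lets us replace the mean by $(I+d\rho)/2$ at cost $C\sqrt n\,\epsilon_n^2$. The trace of $\hat X$ is then ancillary, and the remaining coordinates $2\operatorname{tr}(\sigma_j\hat X)/d$ follow (3). Thus
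$$\Delta(\mathcal Q_n,\mathcal Y_n)\le C(d\epsilon_n+\sqrt n\,\epsilon_n^2),$$
which tends to zero if $d^4/n\to0$. The converse is Theorem 2(b). ∎

## Appendix: Proofs of Lemmas 1–6

**Proof of Lemma 1.** (a) Start from (4). With a beam splitter, divert a fraction $\epsilon$ of the intensity of the first factor, and heterodyne it. After rescaling, the outcome is $Y=(A+\alpha G)U$, where $G$ has independent $CN(0,1/r)$ entries and is independent of $U$. Rotate the remaining modes on the right by $(\operatorname{pol}Y)^{-1}$, and amplify the first factor with gain $1/(1-\epsilon)$. The result has the stated form, with
$$e^{\mathrm iK}=\{\operatorname{pol}(A+\alpha G)\}^{-1}$$
and with $w$ an independent matrix of $CN(0,\epsilon/\{(1-\epsilon)N\})$ entries.

Replace $G$ by its Frobenius projection onto the convex set $\{\|G\|\le\beta^{-1/8}\}$. By (F4), this changes $G$ with probability at most $C\beta$. The projection is a contraction, so (F3) gives the required bounds for the principal logarithm $K$. Replacing $G$ by $G^\dagger$ replaces $K$ by $-K$, which proves symmetry.

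(b) Add an ancilla with canonical Hermitian coordinates $(\hat Q_0,\hat P_0)$. Prepare it in the centered Gaussian state with uncorrelated covariances $\epsilon I/(4N)$ and $(1+\epsilon^{-1})I/(4N)$. The observables
$$\hat Q'=\hat X+\hat Q_0+\mathcal J\hat P_0,\qquad\hat P'=\hat P_0$$
satisfy the canonical commutation relations, because the commutators of $\hat Q_0+\mathcal J\hat P_0$ cancel those of $\hat X=\hat Q-\mathcal J\hat P$. By the Stone–von Neumann theorem, restriction to them is a channel into $r^2$ modes.

Its output is Gaussian with mean $H$. In the coordinates $(x,P)$, its covariance minus that of a coherent state is
$$\frac1{4N}\begin{pmatrix}\epsilon I&\mathcal J\\\mathcal J^\top&\epsilon^{-1}I\end{pmatrix}\ge0.$$
The output is thus $E|H+w+\mathrm iDK\rangle$, where $(w,P)$ is centered Gaussian with this covariance and $K=2\mathcal L^{-1}P$. Truncate $2P/\alpha$ as in (a). ∎

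**Proof of Lemma 2.** Represent the first factor as $L^2$ functions of the Hermitian matrix $P$. Up to a constant, the wave function of $|Q_1+\mathrm iP_1\rangle$ is
$$f(P)=\exp\{-N|P-P_1|^2-2\mathrm iN\langle Q_1,P\rangle\}. \tag{16}$$
Let $W$ act, for each $P$, as right rotation of the second factor by $e^{-\mathrm ik_P}$, where $k_P=2\mathcal L^{-1}P$. Put $R_P=e^{\mathrm iK}e^{-\mathrm ik_P}$ and $\varphi(P)=N\operatorname{Im}\operatorname{tr}(B^\dagger BR_P)$. The overlap formula for coherent vectors gives
$$\big\||BR_P\rangle-e^{\mathrm i\varphi(P)}|B\rangle\big\|^2\le N|B(R_P-I)|^2\le n\epsilon^2\|K-k_P\|^2.$$
Under the density $|f|^2$ we have $E\|k_P-k(Z)\|^2\le C\tau^2$.

The gradient of $\varphi(P)+2N\langle M,P\rangle$ has norm at most $CN\sqrt r\,\epsilon^2(\|K\|+\|k_P\|)$. By the Gaussian Poincaré inequality, this function has variance at most $Cn\epsilon^4(\|K\|+\|k(Z)\|+\tau)^2$. Within the stated error, we may therefore replace $e^{\mathrm i\varphi(P)}$ by a constant times $e^{-2\mathrm iN\langle M,P\rangle}$. By (16), this factor displaces $Z$ by $M$. ∎

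**Proof of Lemma 3.** (a) Let $m_{jsl}$ be the square of the median of $D_j,D_s,D_l$. Put
$$c_{jsl}=\frac{m_{jsl}-D_jD_l}{D_j-D_l},$$
and $c_{jsl}=0$ when $D_j=D_l$, in which case the numerator vanishes. For Hermitian $P$ and $K=2\mathcal L^{-1}P$, define a symmetric bilinear map $q$ and a real cubic form $\phi$ by
$$q(P,P)_{jl}=\frac1{2\mathrm i}\sum_sc_{jsl}K_{js}K_{sl},$$
$$\phi(P)=\phi_0(P)+\langle q(P,P),\mathcal JP\rangle,\qquad\phi_0(P)=\frac16\sum_{j,s,l}m_{jsl}K_{js}K_{sl}K_{lj}.$$
The values of $q$ are Hermitian because $c_{lsj}=-c_{jsl}$.

We show that $q$ is a product, using a device of Potapov and Sukochev (2011). For $D_j<D_l$,
$$c_{jsl}=\begin{cases}D_j,&D_s\le D_j,\\D_j-(D_j+D_s)\dfrac{D_s-D_j}{D_l-D_j},&D_j<D_s<D_l,\\-D_l,&D_s\ge D_l.\end{cases}$$
Their Lemma 5 states that entrywise multiplication by $(D_l-D_j)^{\mathrm it}1(D_j<D_l)$ has norm at most $C_p(1+|t|)$ on $S_p$, $1<p<\infty$. It is stated for integer values $D_j$ and extends to real values by scaling and continuity. Their Lemma 6 gives a function $g_0$, with $\int|t|^j|g_0(t)|dt<\infty$ for all $j\ge0$, such that $u=\int g_0(t)u^{\mathrm it}dt$ for $0<u\le1$. Apply this to $u=(D_s-D_j)/(D_l-D_j)$, and express the three cases through the multipliers with $t=0$. Then $c_{jsl}$ is an integral of products of multipliers in $(j,s)$, $(s,l)$ and $(j,l)$, with integrable norms. So $q$ is a product. The same decomposition applies to $\nabla\phi_0$, and hence $\nabla\phi$ is also given by a product.

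Set $\chi_\pm(P)=P\pm q(P,P)$ and
$$\Phi_\pm(Q+\mathrm iP)=\chi_\pm'(P)^{-\top}\big(Q\pm\nabla\phi(P)\big)+\mathrm i\chi_\pm(P).$$
These maps are tame and fix Hermitian matrices. Their quadratic part is $\pm\mathfrak q(b,b)$, where
$$\mathfrak q(b,b)=\nabla\phi(P)-2q(P,\cdot)^\top Q+\mathrm iq(P,P),\qquad b=Q+\mathrm iP.$$
For $b=\mathrm iDK$ we have $Q=\mathcal JP$. Since $\mathcal J^\top=-\mathcal J$, it follows that $x(\mathfrak q(b,b))=\nabla\phi_0(P)-2\mathcal Jq(P,P)$. The $(j,l)$ entry of this matrix is
$$\frac1{D_j+D_l}\sum_s\{m_{jsl}-(D_j-D_l)c_{jsl}\}K_{js}K_{sl}=\frac{D_jD_l}{D_j+D_l}(K^2)_{jl},$$
which proves (7).

(b) This is a wave packet approximation in the spirit of Hagedorn (1980), with the dependence on $r$ made explicit. We treat the sign $+$; for the other, negate $q$ and $\phi$. Conjugating by a displacement, we may remove $D$ from the means.

By (6), $\chi=\chi_+$ is a diffeomorphism from a Frobenius ball of fixed radius onto its image. For $P$ in that ball define
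$$(Vf)(\chi(P))\,\det\chi'(P)^{1/2}=e^{-2\mathrm iN\phi(P)}f(P),$$
and extend $V$ by any unitary between the two orthogonal complements.

Let $f$ be the normalized wave function (16) of $b=Q_1+\mathrm iP_1$. Write $T=\chi'(P_1)$ and $\Phi_+(b)=Q_2+\mathrm iP_2$. Define a symmetric operator $R$, with $\|R\|\le C$, by $\langle u,Ru\rangle=\phi''(P_1)(u,u)-2\langle Q_2,q(u,u)\rangle$. Let $f_2$ be the unit vector
$$f_2(P_2+Tv)\propto\exp\big\{-N|v|^2-2\mathrm iN\big(\langle Q_2,Tv\rangle+\tfrac12\langle v,Rv\rangle\big)\big\}.$$
It arises from $f$ by a quadratic phase and an affine change of variables. These act on fluctuations by
$$(\dot Q,\dot P)\mapsto\big(T^{-\top}(\dot Q+R\dot P),\,T\dot P\big),$$
which is $\Phi_+'(b)$. So $f_2$ is the Gaussian state in the lemma.

We compare $f$ with $V^\dagger f_2$. Under $|f|^2$, the matrix $u=P-P_1$ is Gaussian with covariance $I/(4N)$, and $P(|u|>c)\le Cr\tau^2$. On $\{|u|\le c\}$ we have $v=u+y$, where $y=T^{-1}q(u,u)$. There
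$$\log\frac{|V^\dagger f_2|}{|f|}=-2N\langle u,y\rangle+\operatorname{tr}\{T^{-1}q(u,\cdot)\}-N|y|^2+O\big(\|q(u,\cdot)\|_{S_2}^2\big).$$
The first two terms are odd in $u$. By (6) and (F4), the last two have absolute expectation $O(r^2\tau^2)$. Using $e^t\ge1+t$, we obtain $\int|f||V^\dagger f_2|\ge1-Cr^2\tau^2$.

Up to sign and an additive constant, the difference of the two phases on this event is
$$2N\{\phi(u)-\langle Ru,y\rangle\}-N\langle y,Ry\rangle.$$
The last term has absolute expectation $O(r^2\tau^2)$. The first is odd, and its gradient has norm at most $CN(\|u\|_{S_4}^2+\|T^{-\top}Ru\|_{S_4}^2)$. By (F4) and the Poincaré inequality, its variance is $O(r^2\tau^2)$. Since $|e^{\mathrm it}-1|^2\le\min(t^2,2|t|)$, the modulus and phase estimates give $\|f-V^\dagger f_2\|^2\le Cr^2\tau^2$ for a suitable constant phase of $f_2$. ∎

**Proof of Lemma 4.** We omit the signs.

*Step 1: reduction to normal laws.* Choose $s\in[1/2,1)$ with $\|\mathcal J\|^2+c\le s\le1-c$. Consider the squeezed vacuum with $Q$-covariance $sI/(4N)$ and $P$-covariance $s^{-1}I/(4N)$. Subtract its covariance from that of $\mathcal T|0\rangle$, and call the difference $\Sigma_0/(4N)$.

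In the coordinates $(x,P)$, the diagonal blocks of $\Sigma_0$ are $(1-s)(I-\mathcal J\mathcal J^\top/s)\ge cI$ and $(1+C_0-1/s)I$. The other blocks are bounded independently of $C_0$. So $cI\le\Sigma_0\le CI$ for a large constant $C_0$.

On $\mathcal A$, (5) and tameness give $\|\Sigma-I\|\le\sqrt r\,[\Sigma-I]_4\le C\beta^{3/8}$. Hence $\mathcal T\gamma(D+b,\Sigma)$ is the image of $N(b,(\Sigma_0+\Sigma-I)/(4N))$ under one fixed channel, which displaces the squeezed vacuum. It suffices to compare the mixture of the laws
$$N\big(x(\Psi),(\Sigma_0+\Sigma-I)/(4N)\big) \tag{17}$$
with $N(h,\Sigma_0/(4N))$.

*Step 2: Taylor expansion.* Put $F(h,K)=x(\Psi(h,K,0))$. Then $F(h,0)=h$. By (7), $F(0,K)$ has no linear or quadratic term, for either sign. Let $\zeta(K)=\{F(h,K)-F(h,-K)\}/2$. Expand the even part of $F$ to fourth order in $K$, and use $\partial_w\Psi(0)=I$. Tameness gives
$$\|x(\Psi)-h-\zeta(K)-x(w)\|_2\le C\big\{\epsilon\|K\|^2+\|K\|^4+\|w\|(\epsilon+\|K\|+\|w\|)\big\},$$
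and the right side has expectation $O(\epsilon\tau)$. It also gives
$$[\zeta'(K)]_4\le C(\epsilon+\|K\|^2). \tag{18}$$

The bilinear map $\mathfrak b=\partial_K\partial_w\Psi(0)$ equals $2\mathfrak q(\mathrm iDK,w)$ or $-2\mathfrak q(\mathrm iDK,w)-\mathrm iwK$, so it is a product. Put $S(K)=\mathfrak b(K,\cdot)+\mathfrak b(K,\cdot)^\top$. Then $(K,Y)\mapsto S(K)Y$ is a product, and
$$[\Sigma-I-S(K)]_2+[S(K)\Sigma_0^{-1}S(K)]_2\le C(\epsilon+\|w\|+\|K\|^2).$$
The right side has expectation $O(\epsilon)$. By (F2), at average cost $C\beta$ we may replace (17) by the normal law with mean $h+\zeta(K)+x(w)$ and covariance $(\Sigma_0+S+\frac12S\Sigma_0^{-1}S)/(4N)$. We may also drop $1_{\mathcal A}$.

Let $\xi_1,\xi_2$ be independent $N(0,\Sigma_0/2)$ matrices, independent of $g$. The new mixture is the law of
$$h+\frac{\xi_1+\xi_2+\theta(g)}{2\sqrt N},\qquad\theta(g)=2\sqrt N\{\zeta(K)+x(w)\}+S(K)\Sigma_0^{-1}\xi_2.$$

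*Step 3: averaging.* Condition on $\xi_2$ and put $t=\|\Sigma_0^{-1}\xi_2\|/\sqrt r$. By (F4), we may assume $t\le\beta^{-1/8}$ at cost $C\beta$. The symmetry of $K$ gives $E\theta(g)=0$. By (6), (18) and admissibility,
$$\|\theta'(g)\|_{S_4}\le C\sqrt\beta\,\big(1+\|K\|^2/\epsilon+t\big)\le C\beta^{1/4}. \tag{19}$$
It remains to compare $\xi_1+\theta(g)$ with $\xi_1$. After a linear change of variables, which preserves (19), we may take $\xi_1$ standard normal. The usual second moment identity [Ingster and Suslina (2003)] is
$$1+\chi^2=E\exp\langle\theta(g_1),\theta(g_2)\rangle,$$
where $g_1,g_2$ are independent copies of $g$.

The Maurey–Pisier inequality [Pisier (1986)] states that $E\Upsilon(\theta(g)-E\theta)\le E\Upsilon(\frac\pi2\theta'(g)\tilde g)$ for Lipschitz $\theta$, convex $\Upsilon$ and an independent copy $\tilde g$ of $g$. Apply it in $g_1$ and then in $g_2$, and integrate out the two new Gaussian vectors. With $J=\frac{\pi^2}4\theta'(g_1)^\top\theta'(g_2)$, this gives
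$$1+\chi^2\le E\det(I-J^\top J)^{-1/2}\le1+CE\|J\|_{S_2}^2\le1+C\big(E\|\theta'(g)\|_{S_4}^2\big)^2.$$
The middle inequality holds because $\|J\|_{S_2}$ is uniformly small by (19). The total variation distance is therefore at most $CE\|\theta'(g)\|_{S_4}^2\le C\beta(1+t^2)$. Averaging over $\xi_2$ completes the proof. ∎

**Proof of Lemma 5.** Fix $m$. For a finitely supported prior $\pi$ and operators $0\le T_\rho\le I$ on $m+s$ copies, put
$$v_j=\max_\Lambda\sum_\rho\pi(\rho)\operatorname{tr}\{T_\rho\Lambda(\rho^{\otimes j})\}.$$
This sequence is nondecreasing. The channels form a compact convex set, so the minimax theorem gives $\delta(\mathcal Q_m,\mathcal Q_{m+s})\le\sup_{\pi,T}(v_{m+s}-v_m)$.

Let $J,J'$ be independent Poisson variables with means $m$ and $2s$. The optimal payoffs in $\mathcal P_m$ and $\mathcal P_{m+2s}$ are $Ev_J$ and $Ev_{J+J'}$, so $E(v_{J+J'}-v_J)\le a$. The event $\{m-s\le J\le m,\ J'\ge2s\}$ has probability at least $c$. Hence $v_{m+s}-v_m\le Ca$.

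Chaining these bounds gives $\Delta(\mathcal Q_j,\mathcal Q_n)\le Ca(1+|j-n|/s)$ for $j\in[n/2,2n]$. Average over $j$ drawn from the Poisson law with mean $n$, which gives probability at most $4/n$ to the other values. ∎

**Proof of Lemma 6.** (a) Integration in polar coordinates shows that $|\omega|^2$ is a mixture of the variables $\Gamma_{m+j}$, $j\ge0$, weighted by the law of the total photon number; compare Daubechies (1988). This gives the inequality. The closure properties correspond to displacements, passive unitaries, partial traces and beam splitters.

(b) Put $y_j=z_j+\sqrt{u_j}\,\xi_j$ and $t_j=\eta_j(1+u_j)/(1+v_j)$. Let $R=\bigotimes_j(t_j/\eta_j)^{\hat n_j/2}$, where $\hat n_j$ is the number operator. This operator is Hilbert–Schmidt. Write $\psi_\omega$ for the coherent vector with amplitude $\omega$.

By Bayes' formula, given a measurement event with effect $F$, the vector $\omega=(y_j/\sqrt{t_j})_j$ has density proportional to $\langle\psi_\omega,RFR\,\psi_\omega\rangle$. It is therefore a Husimi vector. The same holds given the outcome itself, since the trace class valued measure $RF(\cdot)R$ has a density with respect to its trace.

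Finally,
$$z_j=\frac{y_j}{1+u_j}+\sqrt{\frac{u_j}{1+u_j}}\,\xi_j',$$
where the $\xi_j'$ are independent $CN(0,1)$ variables, independent of $y$ and of the outcome. Since $t_j/(1+u_j)^2+u_j/(1+u_j)=s_j$, the claim follows from (a). ∎
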